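\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\HH}{\mathrm H}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dd}{\mathrm d}
\newcommand{\Ca}{\mathcal C}

\title{Cartier operator and diagonal cycles on Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $N^4$ twisted diagonals on the cube of the Fermat curve of degree $N$ generate, modulo algebraic equivalence, a group whose rank is asymptotic to $N^4$, although they span at most $3N^2$ dimensions in cohomology. When $N$ is prime, the rank is $N^4-9N^3+O(N^2)$. The proof rests on an invariant of one-cycles in positive characteristic, built from the Cartier operator.
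\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The Fermat curve $F$ of degree $N$ is a classical testing ground for the difference between homological and algebraic equivalence. For $N=4$, Bruno Harris proved in \cite{Har83} that its Ceresa cycle is not algebraically trivial, and Spencer Bloch proved in \cite{Blo84} that no nonzero multiple of it is. Kenichiro Kimura studied in \cite{Kim00} the companion cycle of \cite{GS95}, the modified diagonal, for some quotients of $F$. Noriyuki Otsubo expressed the Abel--Jacobi invariant through hypergeometric values and checked nontriviality for $4\leq N\leq 1000$ (\cite{Ots12}). Payman Eskandari and Kumar Murty obtained infinite order modulo \emph{rational} equivalence when $N$ has a prime factor larger than $7$ (\cite{EM21}).

Behind the nonvanishing of this one cycle lies a finer problem. Under the automorphisms of $F$, the diagonal of $F^3$ splits into $N^4$ components. Most of them live in a motive of rank one attached to a product of three Jacobi sums, and the conjectures of Beilinson and Bloch concern each of these motives separately. Some components vanish for elementary reasons, and others for subtler ones (see \cite{BS23}). How many survive modulo algebraic equivalence? Their number is the rank $r(N)$ of the group generated by the \emph{twisted diagonals} $\{(y,gy,hy)\}$, with $g,h\in\mu_N\times\mu_N$. Our main result (theorems \ref{main} and \ref{prime}) is that almost all of them survive:
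\[
r(N)=N^4+O\big(N^3(\log N)^{65}\big),\qquad\text{and}\qquad r(N)=N^4-9N^3+O(N^2)\ \text{ for $N$ prime}.
\]
The term $9N^3$ comes from the elementary relations. To our knowledge, it was not known that even a positive proportion of the components is nonzero.

The answer is asymptotic, and we do not determine $r(N)$ exactly: when $N$ is prime, $O(N^2)$ components remain undecided. The implied constants are absolute but large. On the other hand, the nonvanishing criterion from which everything follows is explicit and can be applied for any given $N$.

The article is arranged as follows. In section \ref{sec1}, we work in characteristic $p$. We use the pairing on locally exact forms that Michel Raynaud considered in \cite{Ray82} in order to attach a scalar to a one-cycle, and we prove that this scalar only depends on the rational equivalence class (proposition \ref{invar}). In section \ref{sec2}, we lift these invariants to characteristic zero (proposition \ref{lift}), with the help of the theorem of Merkurjev and Suslin. The general plan, which is to detect a cycle modulo a prime and to exclude torsion through the Galois action, goes back to Bloch (\cite{Blo84}, see also \cite{BST97}). Section \ref{sec3} is devoted to the Fermat curve. The components are indexed by the $N$-torsion points of a real torus of dimension four, and we show that they are nonzero on explicit \emph{open} subsets of this torus (proposition \ref{open}). In section \ref{sec4}, we spread this information along Galois orbits and obtain the rank. The standard facts on torsion points that this requires are proved in an appendix.

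\textbf{Caveat:} All cycle groups in characteristic zero are taken over $\Qb$, even when the cycles are defined over a number field. The prime $p$ serves both as a residue characteristic and as a coefficient prime, but \'etale cohomology of the fiber in characteristic $p$ is never used.

\section{An invariant of one-cycles}\label{sec1}

We construct here some homomorphisms from the Chow group of one-cycles to the ground field. We let $k$ be an algebraically closed field of characteristic $p>0$. For a smooth projective variety $X$ over $k$, we denote by $B(X)$ the space of global $1$-forms that are Zariski locally of the form $\dd a$.

\subsection*{Curves}

Let $t_1,\dots,t_d$ be \'etale coordinates on an open subset of $X$. A rational function $g$ can be written uniquely as $\sum g_I^p\,t^I$ with $0\leq I_j<p$, and on this open subset the $g_I$ are regular wherever $g$ is. The \emph{Cartier operator} on forms of top degree is given by
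\begin{equation}\label{cartier}
\Ca(g\,\dd t_1\wedge\dots\wedge\dd t_d)=g_{(p-1,\dots,p-1)}\,\dd t_1\wedge\dots\wedge\dd t_d .
\end{equation}
We will use its classical properties (see section 7 of \cite{Kat70}). It does not depend on the coordinates, it is additive, it kills exact forms, and $\Ca(h^p\eta)=h\,\Ca(\eta)$. On smooth curves, it commutes with pullback, and a regular form is locally exact if and only if it is killed by $\Ca$.

\begin{dfn}[Raynaud]
If $C$ is a smooth projective curve and $\omega_1,\omega_2\in B(C)$, then $\{\omega_1,\omega_2\}\in\HH^0(C,\Omega^1_C)$ is the form given locally by $\Ca(a\omega_2)$, where $\omega_1=\dd a$.
\end{dfn}

Two primitives of $\omega_1$ differ by some $h^p$, and $\Ca(h^p\omega_2)=0$. The local forms therefore glue, and we may compute with a rational primitive as well. For $c_1,c_2\in k$, we have
\begin{equation}\label{semilin}
\{c_1^p\omega_1,c_2^p\omega_2\}=c_1c_2\{\omega_1,\omega_2\}.
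\end{equation}
We write $\langle-,-\rangle:\HH^1(C,\mathcal O_C)\times\HH^0(C,\Omega^1_C)\to k$ for Serre duality.

\begin{dfn}\label{deftau}
Let $X$ be a smooth projective variety, $\xi\in\HH^1(X,\mathcal O_X)$ and $\omega_1,\omega_2\in B(X)$. For a morphism $f:C\to X$ from a smooth projective curve, we set
\[
\tau(f):=\big\langle f^*\xi,\{f^*\omega_1,f^*\omega_2\}\big\rangle\in k .
\]
The \emph{invariant} $\tau(Z)$ of an integral curve $Z\subset X$ is that of its normalization, and we extend $\tau$ to all one-cycles by additivity.
\end{dfn}

\begin{lem}\label{push}
With these notations, $\tau(f)=\tau(f_*[C])$.
\end{lem}

\begin{proof}
Both sides vanish when $f$ is constant. Otherwise, $f$ factors through a finite morphism $\rho$ to the normalization of its image. The pairing $\{-,-\}$ commutes with $\rho^*$, and $\langle\rho^*-,\rho^*-\rangle=\deg(\rho)\langle-,-\rangle$. (When $\rho$ is inseparable, both sides of the last formula are zero.)
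\end{proof}

\subsection*{Surfaces}

We normalize the residue along a smooth curve $y=0$ on a surface by $\mathrm{Res}(\beta\wedge\dd y/y)=\beta_{|y=0}$.

\begin{lem}\label{recip}
Let $S$ be a smooth projective surface, $D=\sum D_i$ a strict normal crossing divisor and $\eta\in\HH^0(S,\Omega^2_S(D))$. Assume that the residue $\eta_i$ of $\eta$ along $D_i$ is regular for all $i$. Then,
\[
\forall\xi\in\HH^1(S,\mathcal O_S),\qquad\sum_i\langle\xi_{|D_i},\eta_i\rangle=0 .
\]
\end{lem}

\begin{proof}
Consider the adjunction sequence $0\to\Omega^2_S\to\Omega^2_S(D)\to\omega_D\to0$, in which $\omega_D$ is the dualizing sheaf. The image of $\eta$ in $\omega_D$ coincides with the image of $(\eta_i)$ under $\bigoplus\Omega^1_{D_i}\to\omega_D$, because this holds at the generic points of $D$. The class $\xi\cup\eta\in\HH^1(S,\Omega^2_S(D))$ is therefore sent to the sum of the images of the classes $\xi_{|D_i}\cup\eta_i$ in $\HH^1(D,\omega_D)$. This sum is killed by the connecting map to $\HH^2(S,\Omega^2_S)=k$. Up to a sign which does not depend on $i$, the composite $\HH^1(D_i,\Omega^1_{D_i})\to\HH^2(S,\Omega^2_S)=k$ is the trace map of $D_i$.
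\end{proof}

\begin{prop}\label{invar}
The invariant of definition \ref{deftau} induces a homomorphism $\tau:\CH_1(X)\to k$.
\end{prop}

\begin{proof}
We must show that $\tau(\mathrm{div}\,\varphi)=0$ when $\varphi$ is a nonzero rational function on an integral surface $S_0\subset X$. By resolution of singularities for surfaces (\cite{Lip78}), followed by point blowups, there exists a birational morphism $S\to S_0$ from a smooth projective surface on which $\mathrm{div}\,\varphi=\sum n_iD_i$ is supported on a strict normal crossing divisor $D$. This divisor pushes forward to the divisor of $\varphi$ on $S_0$. Thanks to lemma \ref{push}, we may pull back $\xi,\omega_1,\omega_2$ and assume that $X=S$.

Write locally $\omega_1=\dd a$ and $\omega_2=\dd b$, and consider the rational $2$-form
\[
\eta:=\Ca\Big(a\,\omega_2\wedge\frac{\dd\varphi}{\varphi}\Big).
\]
Replacing $a$ with $a+h^p$ adds $h\,\Ca\big(\dd(b\,\dd\varphi/\varphi)\big)=0$. Thus $\eta$ is globally defined.

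The form $a\,\omega_2\wedge\dd\varphi/\varphi$ is a local section of $\Omega^2_S(D)$. If $t$ is a local equation of $D$ and $\theta$ is a regular $2$-form, then $\Ca(\theta/t)=\Ca(t^{p-1}\theta)/t$. It follows that $\eta\in\HH^0(S,\Omega^2_S(D))$.

Choose now coordinates $x,y$ near a general point of $D_i$, with $D_i$ given by $y=0$. For a regular function $g=\sum g_{jl}^p\,x^jy^l$, formula \eqref{cartier} gives
\[
\Ca\Big(g\,\dd x\wedge\frac{\dd y}{y}\Big)=g_{p-1,0}\,\dd x\wedge\frac{\dd y}{y}
\quad\text{and}\quad
\Ca\big(g_{|D_i}\dd x\big)=(g_{p-1,0})_{|D_i}\,\dd x .
\]
In other words, the Cartier operator commutes with the residue. The residue of $\eta$ along $D_i$ is therefore
\[
\Ca\big(n_i\,(a\omega_2)_{|D_i}\big)=n_i\{\omega_{1|D_i},\omega_{2|D_i}\},
\]
which is regular. Lemma \ref{recip} then reads $\sum n_i\tau(D_i)=0$.
\end{proof}

\begin{rmks}
\begin{enumerate}
\item Over an algebraically closed field, the algebraically trivial classes form a divisible subgroup of the Chow group, because this subgroup is generated by images of Jacobians. Since $pk=0$, it is killed by $\tau$.
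\item We expect $\tau$ to factor through the cycle class in logarithmic Hodge--Witt cohomology, for which we refer to \cite{GS88}. We neither prove nor use this.
\end{enumerate}
\end{rmks}

\section{Lifting to characteristic zero}\label{sec2}

An invariant with values in $k$ cannot, by itself, distinguish a cycle of infinite order from a cycle of order $p$. We explain how the Galois action removes this ambiguity.

We let $K\subset\Qb$ be a number field and $\mathcal V$ a valuation ring of $\Qb$ whose residue field $k$ has characteristic $p$. We let $X$ be a smooth projective threefold over $K$, with a smooth projective model over $\mathcal V\cap K$, and we denote its geometric fibers by $\overline X$ and $X_k$. We write $\CH^2(\overline X)/\alg$ for the group of one-cycles modulo algebraic equivalence.

There exists a specialization map $\mathrm{sp}:\CH^2(\overline X)\to\CH^2(X_k)$ that sends a curve to the special fiber of its closure (\cite{Ful98}, section 20.3). For any invariant $\tau$ on $X_k$, the composite $\tau\circ\mathrm{sp}$ kills divisible subgroups. It therefore factors through $\CH^2(\overline X)/\alg$.

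We will need the following:

\begin{thm}[Bloch, Merkurjev--Suslin]\label{MS}
There exists an injective $\mathrm{Gal}(\Qb/K)$-equivariant homomorphism from the $p$-primary torsion subgroup of $\CH^2(\overline X)$ to the \'etale cohomology group $\HH^3(\overline X,\Q_p/\Z_p(2))$.
\end{thm}

\begin{proof}
The map is constructed in \cite{Blo79}, and it is equivariant by transport of structure. Its injectivity is a consequence of \cite{MS82}: see theorem 4.3 of \cite{CT93}.
\end{proof}

\begin{prop}\label{lift}
Assume that some $\sigma\in\mathrm{Gal}(\Qb/K)$ acts on $\HH^3(\overline X,\Q_p/\Z_p(2))$ as a scalar $\lambda\in\Z_p$ with $\lambda\not\equiv1\bmod p$. Let $M\subset\CH^2(\overline X)/\alg$ be generated by finitely many cycles defined over $K$. Then $M$ has no $p$-torsion, and any homomorphism $M\to k$ lifts to a homomorphism $M\to\mathcal V$.
\end{prop}

\begin{proof}
Let $z\in\CH^2(\overline X)$ represent an element $[z]\in M$ killed by $p$. By divisibility, $pz=pz'$ with $z'$ algebraically trivial. After replacing $z$ with $z-z'$, we may assume that $pz=0$. Theorem \ref{MS} then implies that $\sigma z=\lambda z$. Since $\sigma$ acts trivially on $M$, we obtain $(\lambda-1)[z]=0$ and therefore $[z]=0$. Thus $M$ is the direct sum of a free group and a finite group of order prime to $p$, and the last assertion follows.
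\end{proof}

\section{Twisted diagonals}\label{sec3}

We apply the previous constructions to the cube of a Fermat curve.

We fix $N\geq4$ and set $K:=\Q(\mu_N)$. We let $F$ be the smooth projective plane curve with affine equation $u^N+v^N=1$, and $X:=F^3$. The group $G:=\mu_N\times\mu_N$ acts on $F$ by scaling $u$ and $v$. We also consider the compact torus
\[
\T:=\{(x_1,x_2,x_3)\in(\R/\Z)^3,\ x_1+x_2+x_3=0\}.
\]
Its $N$-torsion subgroup $\T[N]$ is identified with the character group of $G$ by $\chi_\alpha(\zeta_1,\zeta_2):=\zeta_1^{N\alpha_1}\zeta_2^{N\alpha_2}$.

\subsection*{The spectrum}

\begin{dfn}
For $g,h\in G$, the \emph{twisted diagonal} $\Delta_{g,h}\subset X$ is the image of $y\mapsto(y,gy,hy)$. We denote by $M$ the subgroup of $\CH^2(\overline X)/\alg$ generated by these curves, and by $r(N)$ its rank. The \emph{spectrum} $\Sigma_N$ is the set of all $(\alpha,\beta)\in\T[N]^2$ such that
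\[
\Delta_{g,h}\mapsto\chi_\alpha(g)\chi_\beta(h)
\]
extends to a homomorphism $M\to\Qb$.
\end{dfn}

\begin{lem}\label{spec}
The set $\Sigma_N$ has $r(N)$ elements, and it is stable under multiplication by $(\Z/N)^\times$.
\end{lem}

\begin{proof}
The group $G^2$ acts on $X$ through the last two factors, and $\Delta_{g,h}=(g,h)\Delta_{1,1}$. Thus $\Hom(M,\Qb)$ is a translation invariant space of functions on $G^2$, and the characters that it contains form a basis. For the second assertion, compose with the automorphisms of $\Qb$.
\end{proof}

\begin{rmks}
\begin{enumerate}
\item By orthogonality of characters, $(\alpha,\beta)\in\Sigma_N$ if and only if the \emph{component} $\sum_{g,h}\chi_\alpha(g)^{-1}\chi_\beta(h)^{-1}\Delta_{g,h}$ is nonzero in $(\CH^2(\overline X)/\alg)\otimes\Qb$.
\item We will always write $\gamma:=-\alpha-\beta$. The homomorphism attached to $(\alpha,\beta)$ sends the curve $\{(g_1y,g_2y,g_3y)\}$ to $\chi_\gamma(g_1)\chi_\alpha(g_2)\chi_\beta(g_3)$. Permuting the factors of $X$, we see that the condition $(\alpha,\beta)\in\Sigma_N$ is symmetric in $\alpha,\beta,\gamma$.
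\end{enumerate}
\end{rmks}

Here are the elementary relations mentioned in the introduction:

\begin{lem}\label{vanish}
Assume that $\alpha,\beta,\gamma$ are nonzero, but that one of the nine coordinates $\alpha_i,\beta_i,\gamma_i$ is zero. Then $(\alpha,\beta)\notin\Sigma_N$.
\end{lem}

\begin{proof}
By symmetry, we may assume that $\beta_i=0$. According as $i=1$, $2$ or $3$, let $\pi:F\to\mathbb P^1$ be the function $v$, $u$ or $u/v$. It is the quotient by a subgroup $H\subset G$ of order $N$ on which $\chi_\beta$ is trivial, and $G$ acts on $\mathbb P^1$ through $\mathbb G_m$. For $h\in G$, the cycle $z_h:=\sum_{h'\in H}\Delta_{1,h'h}$ is the flat pullback of the curve $\{(y,y,\pi(hy))\}\subset F\times F\times\mathbb P^1$. These curves are translates of one another under the connected group $\mathbb G_m$, so that $z_h=z_1$ in $M$. If $(\alpha,\beta)$ were in $\Sigma_N$, we would obtain $N\chi_\beta(h)=N$ for all $h$, and therefore $\beta=0$.
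\end{proof}

\subsection*{Reduction modulo $p$}

We now choose an \emph{odd} prime $p$ which does not divide $N$, and we let $\mathcal V$ and $k$ be as in section \ref{sec2}. The Fermat equation provides a smooth model of $X$.

\begin{lem}\label{homoth}
There exists $\sigma\in\mathrm{Gal}(\Qb/K)$ acting on $\HH^3(\overline X,\Q_p/\Z_p(2))$ as a scalar $\lambda\equiv-1\bmod p$.
\end{lem}

\begin{proof}
By Dirichlet's theorem, there exists a prime $\ell$ with $\ell\equiv-1\bmod N$ and $\ell\equiv1\bmod p$. A place of $K$ above $\ell$ has residue field $\mathbb F_{\ell^2}$, and we let $\sigma$ be a geometric Frobenius at such a place. Over $\mathbb F_{\ell^2}$, the curve $F$ is dominated by the Fermat curve of degree $\ell+1$. The latter has genus $\ell(\ell-1)/2$ and $\ell^3+1$ rational points. It attains the Weil bound, and all the eigenvalues of Frobenius on its $\HH^1$ are thus equal to $-\ell$. Since Frobenius is semisimple on the $\HH^1$ of a curve, $\sigma$ acts on $\HH^i(\overline F,\Z_p)$ as $(-\ell)^i$ for $i=0,1,2$. These modules are free. By the K\"unneth formula, $\sigma$ acts on $\HH^3(\overline X,\Q_p/\Z_p(2))$ as $(-\ell)^3\ell^{-4}=-\ell^{-1}$.
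\end{proof}

\begin{dfn}
A \emph{type} is a triple $A=(A_1,A_2,A_3)$ of positive integers with sum $p+1$. Its \emph{triangle} $T_A\subset\T$ is the image of
\[
\Big\{\frac{A-y}{p},\quad y\in\R_{>0}^3,\ y_1+y_2+y_3=1\Big\},
\]
and its \emph{polynomial} is $P_A:=s^{A_1-1}(1-s)^{A_2-1}\in\mathbb F_p[s]$.
\end{dfn}

The triangle $T_A$ is open in $\T$. The polynomial $P_A$ has degree at most $p-2$, and it therefore has a unique primitive $Q_A$ of degree at most $p-1$ without constant term. If $A'$ is another type, we denote by $c(A,A')\in\mathbb F_p$ the coefficient of $s^{p-1}$ in $Q_AP_{A'}$.

\begin{prop}\label{open}
If $c(A,A')\neq0$, then every $N$-torsion point of $T_A\times T_{A'}$ belongs to $\Sigma_N$.
\end{prop}

\begin{proof}
We work on $F_k$ and set $s:=u^N=1-v^N$, so that $\dd s\neq0$. Let $(\alpha,\beta)$ be an $N$-torsion point of $T_A\times T_{A'}$, and represent $\alpha$ by $(A-y)/p$ as above. The numbers $a_m:=N(A_m-y_m)/p$ are integers. Hence
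\[
i:=Ny_1=NA_1-pa_1\quad\text{and}\quad j:=Ny_2=NA_2-pa_2
\]
are positive integers, and $i+j<N$. It follows that
\[
\omega_\alpha:=u^iv^j\frac{\dd s}{s(1-s)}=N\,u^{i-1}v^{j-1}\frac{\dd u}{v^{N-1}}
\]
is a regular form on the plane curve $F_k$. With $w_\alpha:=u^{-a_1}v^{-a_2}$, we also have
\[
\omega_\alpha=w_\alpha^p\,P_A(s)\,\dd s=\dd\big(w_\alpha^p\,Q_A(s)\big).
\]
Thus $\omega_\alpha\in B(F_k)$ and $g^*\omega_\alpha=\chi_\alpha(g)^{-p}\omega_\alpha$ for $g\in G$. We define $\omega_\beta$ and $w_\beta$ in the same way, using $A'$. Since $Q_AP_{A'}$ has degree less than $2p-1$, we find
\[
\{\omega_\alpha,\omega_\beta\}=w_\alpha w_\beta\,\Ca(Q_AP_{A'}\,\dd s)=c(A,A')\,w_\alpha w_\beta\,\dd s\neq0 .
\]
By Serre duality, there exists $\xi\in\HH^1(F_k,\mathcal O)$ with $\langle\xi,\{\omega_\alpha,\omega_\beta\}\rangle=1$.

Let $\tau$ be the invariant on $X_k$ attached to $\mathrm{pr}_1^*\xi$, $\mathrm{pr}_2^*\omega_\alpha$ and $\mathrm{pr}_3^*\omega_\beta$. A twisted diagonal specializes to the corresponding twisted diagonal of $X_k$, and formula \eqref{semilin} gives
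\[
\tau(\mathrm{sp}\,\Delta_{g,h})=\big\langle\xi,\{g^*\omega_\alpha,h^*\omega_\beta\}\big\rangle=\chi_\alpha(g)^{-1}\chi_\beta(h)^{-1}\in k .
\]
Since $p$ is odd, lemma \ref{homoth} and proposition \ref{lift} allow us to lift $\tau\circ\mathrm{sp}$ to a homomorphism $\widetilde\tau:M\to\mathcal V$. The Fourier coefficient
\[
\sum_{g,h\in G}\chi_\alpha(g)\chi_\beta(h)\,\widetilde\tau(\Delta_{g,h})
\]
reduces to $N^4\neq0$ in $k$, and is therefore nonzero. This shows that $(-\alpha,-\beta)\in\Sigma_N$, and we conclude with lemma \ref{spec}.
\end{proof}

We will use two instances of this criterion:

\begin{lem}\label{types}
\begin{enumerate}
\item If $A=(1,1,p-1)$ and $A'=(p-1,1,1)$, then $c(A,A')\neq0$.
\item If $p=3$, then $c(A,A')\neq0$ whenever $A\neq A'$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case, $Q_AP_{A'}=s\cdot s^{p-2}$. When $p=3$, there are three types, with polynomials $s$, $1-s$ and $1$. If $P_A=e+fs$ and $P_{A'}=e'+f's$, then $c(A,A')=ef'+fe'/2=ef'-fe'$, and no two of our three polynomials are proportional.
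\end{proof}

\begin{rmk}
The reader should be aware of a conflict with the literature. Take $p=3$ and $N=4$, so that the Jacobian $J$ of $F_k$ is supersingular. The points $(\frac14,\frac14,\frac12)$ and $(\frac12,\frac14,\frac14)$ lie in the triangles of two distinct types. The corresponding $\xi,\omega_\alpha,\omega_\beta$ come from $J$, where they define an invariant with $\tau(F_k)=1$ and $\tau([-1]_*F_k)=-1$. The Ceresa cycle of $F_k$ is thus not algebraically trivial. This is incompatible with the assertion in \cite{Gre23} that homological and algebraic equivalence agree in codimension two on supersingular abelian varieties over $\overline{\mathbb F}_p$. We have not examined the argument given there. Our proof of proposition \ref{invar} only uses the Cartier operator, Serre duality and resolution of surfaces.
\end{rmk}

\section{The rank}\label{sec4}

We keep the notations of the previous section. What remains to be done is to count the torsion points of $\T^2$ whose orbit under $(\Z/N)^\times$ avoids our open subsets. We identify $\T^2$ with $(\R/\Z)^4$ through the coordinates $\alpha_1,\alpha_2,\beta_1,\beta_2$.

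\subsection*{General case}

\begin{thm}\label{main}
There exists an absolute constant $C$ such that, for any $N\geq4$ and any odd prime $p$ not dividing $N$,
\[
N^4-Cp^{65}N^3\leq r(N)\leq N^4 .
\]
In particular, $r(N)=N^4+O\big(N^3(\log N)^{65}\big)$.
\end{thm}

\begin{proof}
Let $A,A'$ be as in the first assertion of lemma \ref{types}. Each triangle contains an open square with side $1/(2p)$, defined by $0<y_1,y_2<1/2$. Therefore, $T_A\times T_{A'}$ contains an open cube with side $2/n$, where $n=4p$. By proposition \ref{open} and lemma \ref{spec}, the orbit of an $N$-torsion point outside $\Sigma_N$ avoids this cube. Corollary \ref{count} in the appendix bounds the number of such points by $(2R+1)^4RN^3$, with $R=16(4p)^{13}$. For the last assertion, Chebyshev's estimate shows that the least odd prime not dividing $N$ is $O(\log N)$.
\end{proof}

Recall that the \emph{Griffiths group} $\mathrm{Griff}^2(\overline X)$ is the group of homologically trivial classes in $\CH^2(\overline X)/\alg$.

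\begin{cor}
As $N\to\infty$, the cycles defined over $\Q(\mu_N)$ generate a subgroup of $\mathrm{Griff}^2(\overline X)$ of rank at least $(1-o(1))N^4$. Those defined over $\Q$ generate a subgroup of rank at least $(1-o(1))N^4/\varphi(N)$, where $\varphi$ is Euler's function.
\end{cor}

\begin{proof}
Each K\"unneth summand of $\HH^4(F(\mathbb C)^3,\Z)$ has a factor of even degree, on which $G$ acts trivially. Thus only the characters for which one of $\alpha,\beta,\gamma$ is zero can occur in the image of $M$ in cohomology, and this image has rank at most $3N^2$. The first assertion follows.

The cycles $\sum_{t\in(\Z/N)^\times}\Delta_{g^t,h^t}$ are defined over $\Q$. The homomorphism attached to $(\alpha,\beta)\in\Sigma_N$ takes on them the values $\sum_t\chi_{t\alpha}(g)\chi_{t\beta}(h)$. For distinct orbits in $\Sigma_N$, these functions of $(g,h)$ are linearly independent. Our cycles therefore generate a group of rank at least $r(N)/\varphi(N)$. It remains to subtract $3N^2$.
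\end{proof}

\subsection*{Prime degree}

We now take $p=3$ and use all three triangles. Write $\mathbf 1:=(1,1,1)$ and let $e_1,e_2,e_3$ be the standard basis of $\Z^3$. The types are the $\mathbf 1+e_i$, and we set
\[
U:=\bigcup_{i\neq j}T_{\mathbf 1+e_i}\times T_{\mathbf 1+e_j}\subset\T^2 .
\]
A character $\T^2\to\R/\Z$ is called \emph{primitive} if it is not divisible by any integer larger than $1$. Its kernel is then a torus of dimension three.

\begin{lem}\label{nine}
A primitive character of $\T^2$ whose kernel does not meet $U$ is, up to sign, one of the nine coordinates $\alpha_i,\beta_i,\gamma_i$.
\end{lem}

\begin{proof}
Write the character as $m\cdot\alpha+m'\cdot\beta$ with $m,m'\in\Z^3$. Adding multiples of $\mathbf 1$, we may assume that the smallest coordinate of $m$ is zero, and likewise for $m'$. We set
\[
W:=\max_im_i+\max_jm'_j\geq1\quad\text{and}\quad E_{ij}:=(m+m')\cdot\mathbf 1+m_i+m'_j .
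\]
Let $3\alpha=\mathbf 1+e_i-y$ and $3\beta=\mathbf 1+e_j-y'$, with $y,y'$ running through the open standard simplex. Then $3(m\cdot\alpha+m'\cdot\beta)$ runs through the open interval $(E_{ij}-W,E_{ij})$. By hypothesis, this interval contains no multiple of $3$ when $i\neq j$. In particular, $W\leq3$.

Assume $W=3$. Then $E_{ij}\equiv0\bmod3$ for all $i\neq j$. Given $i\neq i'$, we may take for $j$ the third index, and we obtain $m_i\equiv m_{i'}\bmod 3$. The same holds for $m'$. Thus $m$ and $m'$ are divisible by $3$, which is excluded.

Assume $W=2$. Then $E_{ij}\not\equiv1\bmod3$ for $i\neq j$, so that the sums $m_i+m'_j$ with $i\neq j$ must omit one of the values $0,1,2$. If $m'=0$, primitivity forces $m$ to be a permutation of $(0,1,2)$, and no value is omitted. The case $m=0$ is the same. Hence $m$ and $m'$ are the indicator vectors of nonempty proper subsets $I,I'$ of $\{1,2,3\}$. Now, a product of two nonempty sets contains no pair $(i,j)$ with $i\neq j$ only when both sets are the same singleton. Omitting the value $1$ would thus require that $I$ and its complement are both singletons, which is impossible. Omitting the value $2$ means that $m=m'=e_i$, and omitting the value $0$ means that $m=m'=\mathbf 1-e_i$. In both cases, the character is $\pm\gamma_i$.

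Finally, if $W=1$, the character is $\pm\alpha_i$ or $\pm\beta_i$.
\end{proof}

\begin{thm}\label{prime}
Assume that $N$ is prime. With $O(N^2)$ exceptions, a point $(\alpha,\beta)\in\T[N]^2$ belongs to $\Sigma_N$ if and only if none of the nine coordinates $\alpha_i,\beta_i,\gamma_i$ is zero. In particular,
\[
r(N)=N^4-9N^3+O(N^2).
\]
\end{thm}

\begin{proof}
Let $x\in\T[N]^2\setminus\Sigma_N$. By lemma \ref{spec}, proposition \ref{open} and lemma \ref{types}, the orbit of $x$ avoids $U$. It follows from lemma \ref{fourier} in the appendix that $x$ is killed by a nonzero character taken from a finite list which does not depend on $N$. Write this character as $e\psi$, with $e\geq1$ and $\psi$ primitive. We may assume that the prime $N$ is larger than all the integers $e$ that occur, and then $\psi(x)=0$.

Suppose that $\psi$ is not, up to sign, one of the nine coordinates. By lemma \ref{nine}, $U\cap\ker\psi$ is a nonempty open subset of $\ker\psi\simeq(\R/\Z)^3$. Corollary \ref{count}, applied to a cube inside this open subset, leaves only $O(N^2)$ possibilities for $x$. Thus, with $O(N^2)$ exceptions, a point outside $\Sigma_N$ has a zero coordinate.

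Conversely, by lemma \ref{vanish}, a point with a zero coordinate is outside $\Sigma_N$ unless one of $\alpha,\beta,\gamma$ is zero, and this concerns at most $3N^2$ points. Lastly, the nine coordinates define nine distinct hyperplanes of $\T[N]^2\simeq\mathbb F_N^4$, whose union has $9N^3+O(N^2)$ elements.
\end{proof}

\appendix
\section{Appendix}

We prove a quantitative form of a well known principle: the Galois orbit of a torsion point of a torus is well distributed, unless the point satisfies a short linear relation (see \cite{Law91} for a related qualitative statement). No originality is claimed here.

We fix integers $1\leq d\leq4$ and $n\geq2$, as well as an open cube $\Omega\subset(\R/\Z)^d$ with side $2/n$. We set $R:=16n^{3d+1}$ and write $|m|:=\max|m_i|$ for $m\in\Z^d$.

\begin{lem}\label{fourier}
Let $x\in(\R/\Z)^d$ be an $N$-torsion point such that $tx\notin\Omega$ for all $t\in(\Z/N)^\times$. Then there exists $m\in\Z^d$ with $0<|m|\leq R$ and $m\cdot x=0$.
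\end{lem}

\begin{proof}
The function $\max(0,1-n|y|)$ on $[-1/2,1/2]$ has Fourier coefficients $c_0=1/n$ and $c_j=n\sin^2(\pi j/n)/(\pi j)^2$ for $j\neq0$. They are nonnegative and their sum is $1$. A product of $d$ translates of this function gives a function $w$ that vanishes outside $\Omega$ and satisfies
\[
\widehat w(0)=n^{-d},\qquad\sum_m|\widehat w(m)|=1,\qquad\sum_{|m|>L}|\widehat w(m)|\leq\frac{2dn}{\pi^2L}\leq\frac nL
\]
for any integer $L\geq1$. We take $L:=2n^{d+1}$.

Denote by $e_m$ the order of $m\cdot x$ in $\R/\Z$. The average of $\exp(2\pi\sqrt{-1}\,t\,m\cdot x)$ over $t\in(\Z/N)^\times$ is $\mu(e_m)/\varphi(e_m)$, where $\mu$ is the M\"obius function. Since the average of $w(tx)$ is zero, we obtain
\[
n^{-d}\leq\sum_{m\neq0}\frac{|\widehat w(m)|}{\varphi(e_m)}\leq\frac{n^{-d}}2+\max_{0<|m|\leq L}\frac1{\varphi(e_m)} .
\]
There exists therefore $m$ with $0<|m|\leq L$ and $\varphi(e_m)\leq2n^d$. We then have $e_m\leq2\varphi(e_m)^2\leq8n^{2d}$, and the vector $e_mm$ has the required properties.
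\end{proof}

\begin{cor}\label{count}
The number of $N$-torsion points of $(\R/\Z)^d$ whose orbit under $(\Z/N)^\times$ avoids $\Omega$ is at most $(2R+1)^dR\,N^{d-1}$.
\end{cor}

\begin{proof}
There are fewer than $(2R+1)^d$ vectors $m$ with $0<|m|\leq R$. Each of them kills exactly $\gcd(m_1,\dots,m_d,N)\,N^{d-1}\leq RN^{d-1}$ points of order dividing $N$.
\end{proof}

\end{document}
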